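\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\Zz}{{\mathbb Z}}
\newcommand{\Tt}{{\mathbb T}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\F}{{\mathcal F}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\R}{{\mathcal R}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\title[Anomalous dissipation for generic forces]{Anomalous dissipation of energy for generic smooth forces in three dimensional periodic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\section{Introduction}
A turbulent fluid in three dimensions is believed to lose energy at a rate which is set by its large scale motion and which survives the removal of viscosity \cite{Frisch}. Consider the Navier-Stokes equations
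\begin{equation}\label{nse}
\pa_t u+u\cdot\na u+\na p-\nu\Delta u=f,\qquad \na\cdot u=0
\end{equation}
on $\Tt^3=\Rr^3/2\pi\Zz^3$, with a smooth force that depends neither on time nor on $\nu$, and let
\[
\epsilon=\nu\langle|\na u|^2\rangle,\qquad U=\langle|u|^2\rangle^{\frac12},
\]
where the brackets denote averages in space and over long times. The zeroth law of turbulence says that $\epsilon$ stays away from zero as $\nu\to0$, while $U$ stays bounded. This would saturate the bound $\epsilon\le C(U^3+\nu U^2)$ of Doering and Foias \cite{DF}. Some restriction on $U$ is an essential part of the question, because laminar flows with $U\sim\nu^{-1}$ have $\epsilon\to\infty$. The mild restriction $\nu U^2\to0$ is known as weak anomalous dissipation. Conditions of this kind are the hypotheses under which Kolmogorov's four-fifths law has been derived \cite{NT,BCPW}.

Most of the known examples concern a finite time interval. Bru\`e and De Lellis \cite{BD} produced solutions of (\ref{nse}) with nonvanishing dissipation by letting a planar flow mix the third velocity component. Later constructions reach Onsager's exponent \cite{BCCDS,CP}, use time independent forces \cite{JS}, and satisfy versions of the four-fifths law \cite{HPZZ,Novack}. The problem in which the time average is taken first, and the viscosity is removed afterwards, is the subject of the paper \cite{CTV} by Constantin, Tarfulea and Vicol, which is our starting point. They prove that $\epsilon\to0$ for the damped critical surface quasi-geostrophic equation, in the line of the result \cite{CR} on enstrophy in two dimensions. In three dimensions the closest result is due to Cheskidov \cite{Ches}, who saturates the Doering-Foias bound with time periodic forces that converge in $C(\Rr;L^2)$. In all these three dimensional examples the force is built for the purpose, changes with the viscosity, and is controlled at best in H\"older norms.

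Here the force is fixed, smooth, time independent and \emph{generic}. We show that there is a dense $G_\delta$ set of $C^\infty$ forces $f$ on $\Tt^3$ with the following property. For every $\epsilon_0>0$, the equations (\ref{nse}) have smooth stationary solutions $u^{(\nu)}$, along a sequence $\nu\to0$, such that
\begin{equation}\label{main}
\nu\langle|\na u^{(\nu)}|^2\rangle\to\epsilon_0,\qquad
\|u^{(\nu)}\|_{L^\infty}\le\Big(\log\frac1\nu\Big)^{25}.
\end{equation}
Thus weak anomalous dissipation occurs for a generic force, and for such a force the Doering-Foias bound is sharp up to a power of the logarithm of the Reynolds number. The solutions obey the four-fifths law at all scales between $\nu^{\frac12}$ and $1$, up to logarithmic factors at the two ends. The precise statement is Theorem \ref{generic}. We also prove, in Theorem \ref{every}, that for \emph{every} smooth force (\ref{main}) can be achieved as $\nu\to0$ without passing to a sequence, if the force is allowed a correction that tends to zero in $C^\infty$.

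This falls short of the zeroth law in three respects. The velocity grows logarithmically. The solutions carry a mean flow, of the same logarithmic size, whereas \cite{CTV,DF} work with mean zero velocities. Finally, they are particular stationary states, and we do not claim that they are stable or that they are reached from a fixed initial datum.

The mechanism is the following. A fast uniform stream passes through the force field, and its streamlines become slightly wavy. A small Fourier mode of the force, nearly resonant with the stream, maintains a strong parallel shear. We superpose thin layers, of thickness close to $\nu^{\frac12}$, which slide slowly across this shear in alternating directions. They turn the shear into streaks, and the streaks dissipate the energy. Because the streamlines are wavy, a streak feels an average sideways force, and this force maintains the sliding. The loop has a positive growth rate, which is balanced by viscosity. The layers therefore need no forcing at their own scale, and this is why the force can be smooth.

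The equations for the layers lose a derivative. We solve them only for frequencies up to a cutoff $K$ slightly larger than $\log\frac1\nu$. The solution is bounded in an analytic norm, so the error is of size $e^{-K}$ and is smaller than any power of $\nu$. The logarithm in (\ref{main}) is the price of the cutoff. A category argument then removes the error.

Several of these ideas come from earlier work. The growth of short waves along streamlines is the instability of \cite{Bayly,FV,LH}, and its balance with viscosity appears in the asymptotic theory of G\"ortler vortices \cite{HL}. The formation of streaks is the lift-up effect \cite{EP}. The feedback through waviness is akin to the Craik-Leibovich mechanism \cite{CL} and to the self-sustaining process of \cite{Waleffe}. Large oscillations with a single phase were studied in \cite{Cheverry}. Waves amplified by shear and damped by viscosity, with a smooth residual force, are used in the blow up construction \cite{OpenAI} (see \cite{LR}). Forced flows near a constant Diophantine stream were constructed in \cite{BM,FM}, and the generic nondegeneracy of stationary solutions goes back to \cite{FT}. The proofs below do not depend on any of these works.

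Section 2 collects some general facts about stationary solutions. Section 3 describes the stream and the shape of its streamlines. The equations for the layers are derived in section 4, and they are solved in section 5, where Theorem \ref{every} is proved. Section 6 contains the result for generic forces and some final comments.

\section{Stationary Navier-Stokes Equations}
Integrals over tori and spheres are normalized to have total mass one, and from now on $\langle\phi\rangle$ is the average over $\Tt^3$. We denote by $\F$ the Fr\'echet space of smooth, real, divergence-free vector fields on $\Tt^3$ with mean zero, with the $C^\infty$ topology. For a smooth divergence-free $u$, of arbitrary mean, we put
\[
N_\nu(u)={\mathbb P}(u\cdot\na u)-\nu\Delta u\in\F,
\]
where $\mathbb P$ is the Leray projector. The stationary solutions of (\ref{nse}) with $f\in\F$ are the solutions of $N_\nu(u)=f$. For them, long time averages are just spatial averages, so $U=\|u\|_{L^2}$ and
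\begin{equation}\label{balance}
\epsilon=\nu\|\na u\|_{L^2}^2=(f,u)_{L^2}.
\end{equation}
Testing the equation with $f$ gives $\|f\|_{L^2}^2\le\|\na f\|_{L^\infty}U^2+\nu\|\Delta f\|_{L^2}U$. Since $\epsilon\le\|f\|_{L^2}U$, we recover the bound of \cite{DF}, with no assumption on the mean:
\begin{equation}\label{df}
\|f\|_{L^2}\,\epsilon\le\|\na f\|_{L^\infty}U^3+\nu\|\Delta f\|_{L^2}U^2 .
\end{equation}
In two dimensions the enstrophy balance $\nu\|\Delta u\|_{L^2}^2=-(\Delta f,u)_{L^2}$ and interpolation give $\epsilon^2\le\nu U^3\|\Delta f\|_{L^2}$, as in \cite{AD}. Therefore (\ref{main}) is impossible in two dimensions.

The longitudinal structure function of order three is
\[
S_\parallel(\ell)=\int_{{\mathbb S}^2}\Big\langle\big((u(\cdot+\ell n)-u)\cdot n\big)^3\Big\rangle\,dn .
\]
The next lemma is a form of the K\'arm\'an-Howarth-Monin relation; compare \cite{NT,BCPW,Novack}.

\begin{lemma}\label{fourfifths}
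If $N_\nu(u)=f$, then for every $\ell>0$
\[
\Big|\frac{S_\parallel(\ell)}{\ell}+\frac45\epsilon\Big|\le C\big(\ell^2\|\Delta f\|_{L^2}U+\nu\ell^{-2}U^2\big),
\]
where $C$ is an absolute constant.
\end{lemma}
We expand the cube. The two pure terms cancel, and the two mixed terms agree after a translation and the change $n\mapsto-n$. Hence
\[
S_\parallel(\ell)=6\int_{{\mathbb S}^2}\big\langle(u\cdot n)^2\,u(\cdot+\ell n)\cdot n\big\rangle\,dn .
\]
If $c\cdot k=0$, polar coordinates around $k$ give
\[
\int_{{\mathbb S}^2}n_in_j(c\cdot n)e^{i\ell k\cdot n}dn=\frac{i\ell}{15}H(\ell|k|)(c_ik_j+c_jk_i),
\]
where $H(r)=\frac{15}{4r}\int_{-1}^1t(1-t^2)\sin(rt)\,dt$. Let $H_\ell$ be the Fourier multiplier with symbol $H(\ell|k|)$. Expanding $u(\cdot+\ell n)$ in a Fourier series and integrating by parts, we find
\[
S_\parallel(\ell)=-\frac45\ell\,(u\cdot\na u,H_\ell u)_{L^2}=-\frac45\ell\,(f+\nu\Delta u,H_\ell u)_{L^2}.
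\]
The lemma follows from (\ref{balance}) and the bounds $|H(r)-1|\le Cr^2$ and $r^2|H(r)|\le C$.

\medskip
The second lemma will turn approximate solutions into exact ones.

\begin{lemma}\label{open}
Let $\nu>0$, and let $\mathcal V$ be a subset of the space of smooth divergence-free fields which is open for the $C^1$ norm. Then $N_\nu(\mathcal V)$ is contained in the closure of its interior in $\F$.
\end{lemma}
Let $u\in\mathcal V$, and let $H^r_\sigma$ be the closure of $\F$ in $H^r$. The map $v\mapsto N_\nu(tu+v)$ is smooth from $H^3_\sigma$ to $H^1_\sigma$. Its derivative at $v=0$ is $-\nu\Delta(I+tT)$, where
\[
Tv=(-\nu\Delta)^{-1}{\mathbb P}(u\cdot\na v+v\cdot\na u)
\]
is compact in $H^3_\sigma$. So the derivative is invertible for all $t$ outside a discrete set. Take such a $t$ with $tu\in\mathcal V$. By the inverse function theorem, every $f\in\F$ which is close to $N_\nu(tu)$ in $H^1$ equals $N_\nu(tu+v)$ for some $v$ small in $H^3\subset C^1$. This $v$ is smooth by elliptic regularity. Thus $N_\nu(tu)$ is an interior point of $N_\nu(\mathcal V)$. Letting $t\to1$ proves the lemma.

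\section{The Background Flow}
We will use an orthonormal frame $e_1,e_2,e_3$ adapted to the force. The stream flows along $e_1$, the shear varies along $e_2$, and the layers are normal to $e_3$. From now on, components and partial derivatives refer to this frame. The second vector will be rational, $e_2=a_2/|a_2|$ with $a_2\in\Zz^3$.

\begin{defi}
A frequency $k\in\Zz^3$ is slow if $k\in\Rr a_2$, and fast otherwise. A function of $y\in\Tt^3$ is slow (fast) if all its frequencies are slow (fast). The slow part of $\phi$ is denoted by $[\phi]$.
\end{defi}
The projection $[\,\cdot\,]$ commutes with derivatives and with multiplication by slow functions. In particular, a slow function times a fast function is fast. Moreover $\pa_1[\phi]=\pa_3[\phi]=0$. We set
\[
s(y)=\sin(a_2\cdot y).
\]
The waviness of the streamlines will be given by a vector field $\xi$. Its averaged effect on the layers is described by the slow function
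\begin{equation}\label{q}
q=-\pa_2\big[(\pa_1\xi_2)^2+(\pa_1\xi_3)^2\big]-2\big[\pa_1\xi_1\,\pa_1^2\xi_2\big]
\end{equation}
and by the matrices
\begin{equation}\label{M}
\M=-q\begin{pmatrix}s&-s^2\\1&-s\end{pmatrix},\qquad \overline\M=\langle\M\rangle .
\end{equation}

\begin{prop}\label{background}
Let $\mathcal U$ be a nonempty open subset of $\F$. There exist a frame as above and a fast trigonometric polynomial $\xi\in\F$ with the following properties.

{\rm(a)} There is $c>0$ such that $|e_1\cdot k|\ge c/|k|$ for all fast $k$.

{\rm(b)} $\pa_1^2\xi\in\mathcal U$.

{\rm(c)} The eigenvalues of $\overline\M$ are $\pm b_0$, with $b_0>0$.
\end{prop}
Pick a trigonometric polynomial $f_0\in\mathcal U$. Its frequencies are nonzero and finite in number, so there is $a_1\in\Zz^3\setminus\{0\}$ which is orthogonal to none of them. Take $a_2\in\Zz^3\setminus\{0\}$ orthogonal to $a_1$, and let $a_3=a_1\times a_2$. For a small quadratic irrational $\mu>0$ we define
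\[
e_1=\frac{a_1+\mu a_3}{|a_1+\mu a_3|},\qquad e_2=\frac{a_2}{|a_2|},\qquad e_3=e_1\times e_2,\qquad \kappa=e_1\cdot a_3 .
\]
If $k$ is fast, the integers $a_1\cdot k$ and $a_3\cdot k$ are not both zero. So (a) is Liouville's inequality for $\mu$. Note that $\kappa>0$, and that $\kappa\to0$ as $\mu\to0$. In the rest of this proof, $O(1)$ means bounded uniformly in $y$ and in small $\mu$.

The frequencies of $f_0$ are fast, and $e_1\cdot k$ stays away from zero on them as $\mu\to0$. Hence $\xi^0=\pa_1^{-2}f_0$ and its derivatives are $O(1)$. The vector $d=e_2-|a_2||a_3|^{-2}a_3$ is orthogonal to $a_2+a_3$. We put
\[
\xi=\xi^0+\xi^1,\qquad \xi^1=\kappa^{-\frac32}\Big(e_2\cos(a_3\cdot y)+d\cos\big((a_2+a_3)\cdot y\big)\Big).
\]
This field is fast and divergence-free. Both frequencies $a_3$ and $a_2+a_3$ have first component $\kappa$, so $\pa_1^2\xi^1=-\kappa^2\xi^1\to0$ in $\F$. This gives (b) for small $\mu$.

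We now compute $q$. Since $d\cdot e_1$ is of order $\kappa$, both $\pa_1\xi_1$ and $\pa_1^2\xi$ are $O(1)$, together with their derivatives. Therefore $q=-\pa_2[|\pa_1\xi|^2]+O(1)$. The product $\pa_1\xi^0\cdot\pa_1\xi^1$ is fast, because none of its frequencies is orthogonal to $a_1$. Using $d\cdot e_2=1$ we have
\[
\big[|\pa_1\xi^1|^2\big]=\kappa^{-1}\Big(\frac{1+|d|^2}{2}+\cos(a_2\cdot y)\Big).
\]
It follows that $q=\kappa^{-1}|a_2|s+O(1)$. Consequently $\langle qs\rangle=\frac{|a_2|}{2\kappa}+O(1)$, while $\langle q\rangle$ and $\langle qs^2\rangle$ are $O(1)$. The matrix $\overline\M$ has trace zero, and
\[
\det\overline\M=-\langle qs\rangle^2+\langle q\rangle\langle qs^2\rangle<0
\]
for small $\mu$. This gives (c) and completes the proof.

\medskip
We fix the frame and the field $\xi$. All constants below may depend on them. We will work with functions of $(y,\theta)\in\Tt^3\times\Tt$, where $\theta$ is the phase of the layers, and with the norm
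\[
\|\phi\|=\sum_{k\in\Zz^3,\,m\in\Zz}e^{|k|+|m|}\,|\widehat\phi(k,m)| .
\]
This norm is submultiplicative, it is not increased by projections onto sets of frequencies, and it controls every $C^r(\Tt^4)$ norm. From now on $\phi=O(\delta)$ means $\|\phi\|\le C\delta$.

Let $X$ be the flow of $\xi$ at a small time $\eta>0$. It is a volume preserving diffeomorphism of $\Tt^3$, and
\begin{equation}\label{X}
X(y)=y+\eta\xi+\tfrac12\eta^2\,\xi\cdot\na\xi+O(\eta^3).
\end{equation}
Since $\xi$ is entire, this expansion holds uniformly in the complex strip $|{\rm Im}\,y|\le2$ for small $\eta$. It therefore holds in the norm $\|\cdot\|$, and it may be differentiated any fixed number of times. Let $J$ be the Jacobian matrix of $X$, and let $(g^{ij})=(J^TJ)^{-1}$. If $V$ is divergence-free, then so is the field $u$ defined by $u\circ X=JV$, and
\begin{equation}\label{push}
(u\cdot\na u-\nu\Delta u)\circ X=V\cdot\na(JV)-\nu\,\pa_i\big(g^{ij}\pa_j(JV)\big).
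\end{equation}

We call a vector \emph{tangential} if it lies in the span of $e_1,e_2$, and we identify it with its two components. We write $\xi'=\xi_1e_1+\xi_2e_2$. Let $J'$ be the $3\times2$ matrix with columns $\pa_1X,\pa_2X$, and let
\[
h=J'^TJ',\qquad \Pi=h^{-1}J'^T,\qquad \Gamma(c,c')=\Pi\sum_{i,j=1}^2c_ic_j'\,\pa_i\pa_jX
\]
for tangential $c,c'$. Then $\Pi Jc=c$ for tangential $c$. The coefficients of $\Gamma$ are the Christoffel symbols of the deformed layers.

\begin{lemma}\label{christoffel}
We have $\Gamma=\eta\Gamma^{(1)}+\eta^2\Gamma^{(2)}+O(\eta^3)$, where the coefficients of
\[
\Gamma^{(1)}(c,c')=\sum_{i,j=1}^2c_ic_j'\,\pa_i\pa_j\xi'
\]
are fast. Moreover,
\begin{equation}\label{qgamma}
e_2\cdot\big[2\Gamma^{(2)}(e_1,e_1)-4\Gamma^{(1)}(e_1,\pa_1\xi')\big]=q .
\end{equation}
\end{lemma}
The first statement is immediate from (\ref{X}). For $i,j\in\{1,2\}$ we have
\begin{gather*}
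\pa_iX\cdot\pa_1^2X=\eta\,\pa_1^2\xi_i+\eta^2\big(\pa_i\xi\cdot\pa_1^2\xi+\tfrac12\pa_1^2(\xi\cdot\na\xi_i)\big)+O(\eta^3),\\
(h^{-1})_{ij}=\delta_{ij}-\eta(\pa_i\xi_j+\pa_j\xi_i)+O(\eta^2).
\end{gather*}
Multiplying, we obtain
\[
e_2\cdot\Gamma^{(2)}(e_1,e_1)=\pa_2\xi_3\,\pa_1^2\xi_3-\sum_{j=1}^2\pa_j\xi_2\,\pa_1^2\xi_j+\tfrac12\pa_1^2(\xi\cdot\na\xi_2).
\]
Let $I=e_2\cdot\Gamma^{(1)}(e_1,\pa_1\xi')=\sum_{j=1}^2\pa_1\xi_j\,\pa_j\pa_1\xi_2$. Because $[\pa_1\phi]=0$, we may integrate by parts in $\pa_1$ inside the bracket. This gives
\[
2e_2\cdot[\Gamma^{(2)}(e_1,e_1)]=-\pa_2[(\pa_1\xi_3)^2]+2[I].
\]
So the left side of (\ref{qgamma}) equals $-\pa_2[(\pa_1\xi_3)^2]-2[I]$. Since
\[
2[I]=2[\pa_1\xi_1\,\pa_1^2\xi_2]+\pa_2[(\pa_1\xi_2)^2],
\]
this is (\ref{q}).

\section{The Equations for the Layers}
For small $\nu>0$ we define
\begin{equation}\label{param}
L=\log\frac1\nu,\qquad K=\lceil L^{\frac87}\rceil,\qquad \rho=K^{-3},\qquad \eta=\rho^{14},\qquad \Lambda=\Big(\frac{b_0\rho^8}{\nu}\Big)^{\frac12}.
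\end{equation}
The wave vector of the layers is a point $\zeta=\zeta_1e_1+\lambda e_3$ of $\Zz^3$ such that
\begin{equation}\label{zeta}
|\zeta_1|\le C\Lambda^{-\frac12},\qquad |\lambda-\Lambda|\le\Lambda^{\frac34}.
\end{equation}
To find it, we apply Minkowski's theorem to the planar lattice $\Zz^3\cap e_2^\perp$. This yields a lattice point $\zeta'\ne0$ with $|\zeta'_1|\le C\Lambda^{-\frac34}$ and $|\zeta_3'|\le\Lambda^{\frac34}$. By Proposition \ref{background}(a), $|\zeta'_3|\ge c\Lambda^{\frac34}$ for some $c>0$. We multiply $\zeta'$ by the integer nearest to $\Lambda/\zeta_3'$, which has size at most $C\Lambda^{\frac14}$. Note that $\lambda\le\nu^{-\frac12}$ for small $\nu$, and that $\lambda$ exceeds every fixed power of $K$.

Functions of $(y,\theta)$ will eventually be restricted to $\theta=\zeta\cdot y$. The gradient of the restriction is the restriction of $D\phi$, where
\[
D_1=\pa_1+\zeta_1\pa_\theta,\qquad D_2=\pa_2,\qquad D_3=\pa_3+\lambda\pa_\theta .
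\]
The symbol $\na$ acts on $y$ only, and the words slow and fast still refer to the frequency in $y$. We write $\phi^\circ$ for $\phi$ minus its average in $\theta$. We denote by $P$ the projection onto the frequencies with $|k|\le K$ and $0<|m|\le K$. On trigonometric polynomials with $|k|\le2K$ and $0<|m|\le K$, each of $\pa_j$ and $\pa_\theta$ has norm at most $2K$, and $D_3$ has an inverse of norm at most $2/\lambda$.

The unknowns are two real numbers $b>0$ and $\omega$, a real slow function $v=(v_1,v_2)$ with $Pv=v$, and a real fast tangential field $Y$ with $PY=Y$. In this section we assume that
\begin{equation}\label{bounded}
b+|\omega|+\|v\|+\|Y\|\le C_0,
\end{equation}
and constants may depend on $C_0$. We set
\[
A=v_1-sv_2,\qquad Z=Y-2A\,\pa_1\xi',
\]
so that $A$ is slow and $Z$ is fast. The background flow and the layers are
\begin{equation}\label{ansatz}
V_0=(\rho^{-7}+\rho^{-6}s)\,e_1+\rho^7e_2,\qquad w=\rho^{-4}A\,e_1+\rho^9v_2\,e_2+\rho^{10}Z .
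\end{equation}
The full velocity, in the coordinates given by $X$, is
\[
V=V_0+w+\lambda^{-1}(\rho^8\omega+z)e_3,\qquad z=-\lambda D_3^{-1}(D_1w_1+D_2w_2),
\]
and it satisfies $D\cdot V=0$. We will use the relations
\begin{equation}\label{sizes}
w_1=O(\rho^{-4}),\qquad w_2=O(\rho^9),\qquad \pa_1w=\rho^{10}\pa_1Z,\qquad z=O(\rho^9K).
\end{equation}
The viscosity is, for the moment, the unknown number $\widetilde\nu=\rho^8b\lambda^{-2}$. In view of (\ref{push}) we consider
\[
\A=V\cdot D(JV)-\widetilde\nu\,D_i\big(g^{ij}D_j(JV)\big).
\]
This expression contains no positive power of $\lambda$. A term which contains $\lambda^{-1}$ or $\zeta_1$ has norm at most $\lambda^{-\frac12}K^C$, and in particular it is $O(\rho^{20})$. With $W=V_0+w$ we therefore have
\begin{equation}\label{Aexp}
\begin{split}
\A={}&J\Big(W\cdot\na W+(\rho^8\omega+z)\pa_\theta w-\rho^8b\,g^{33}\pa_\theta^2w\Big)\\
&+\sum_{i,j=1}^2W_iW_j\,\pa_i\pa_jX+O(\rho^{20}).
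\end{split}
\end{equation}
The component of $\A^\circ$ normal to the layers will be absorbed by a pressure $p$, and the tangential components will be made small. We define
\begin{equation}\label{pR}
p=-D_3^{-1}P(\pa_3X\cdot\A),\qquad \R=\Big(\Pi\A+h^{-1}(D_1p,D_2p)\Big)^\circ .
\end{equation}
The first two components of $(J^T\A+Dp)^\circ$ are $h\R$, and the third is $(1-P)(\pa_3X\cdot\A)^\circ$. Hence
\begin{equation}\label{residual}
\big(\A+J^{-T}Dp\big)^\circ=J^{-T}\Big(h\R,\;(1-P)(\pa_3X\cdot\A)^\circ\Big).
\end{equation}
Finally, we split $\R$ into a rescaled fast part and a rescaled slow part,
\begin{equation}\label{EF}
E=\rho^{-3}(\R-[\R]),\qquad F=\Big(\rho^{-3}[\R_1]+\rho^{-16}s[\R_2],\;\rho^{-16}[\R_2]\Big).
\end{equation}
These are continuous functions of the unknowns.

\begin{prop}\label{expansion}
Let $\D=\omega\pa_\theta-b\pa_\theta^2$. Under the assumption (\ref{bounded}),
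\begin{align}
E&=\pa_1Y+O(\rho K),\label{Eexp}\\
F&=\pa_2v+\rho(\D v-\M v)+O\big(\rho\|Y\|+\rho^2K^2\big).\label{Fexp}
\end{align}
\end{prop}
The pressure contributes $O(\rho^{20})$ to $\R$, because $\|p\|\le\lambda^{-1}K^C$. Since $g^{33}-1=O(\rho^{14})$, replacing $g^{33}$ by $1$ in (\ref{Aexp}) produces an error $O(\rho^{18}K^2)$. We apply $\Pi$ to (\ref{Aexp}) and drop the terms which do not depend on $\theta$. This gives
\[
\R=(V_0\cdot\na w+w\cdot\na V_0)+2\Gamma(V_0,w)+\rho^8\D w+Q^\circ+O(\rho^{18}K^2),
\]
where $Q=w\cdot\na w+z\pa_\theta w+\Gamma(w,w)$. We examine the four terms in turn.

\emph{Transport.} Since $V_0$ is slow, the slow part of $V_0\cdot\na w+w\cdot\na V_0$ is exactly
\[
\rho^3(\pa_2A+v_2\,\pa_2s)\,e_1+\rho^{16}\pa_2v_2\,e_2 .
\]
Its fast part is $\rho^3\pa_1Z+O(\rho^4K)$.

\emph{Curvature.} We have $V_0=\rho^{-7}(e_1+O(\rho))$ and $w=\rho^{-4}(Ae_1+O(\rho))$. By Lemma \ref{christoffel},
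\[
2\Gamma(V_0,w)=2\rho^3A\,\pa_1^2\xi'+O(\rho^4).
\]
The slow part is much smaller, because $\Gamma^{(1)}(V_0,[w])$ is fast. What remains of it is
\[
2[\Gamma(V_0,w)]=2\rho^{17}\Big([\Gamma^{(1)}(e_1,Z)]+A[\Gamma^{(2)}(e_1,e_1)]\Big)+O(\rho^{18}).
\]
We insert $Z=Y-2A\pa_1\xi'$ and use (\ref{qgamma}). The second component becomes
\[
\rho^{17}qA+O\big(\rho^{17}\|Y\|+\rho^{18}\big),
\]
and the first component is $O(\rho^{17})$.

\emph{Viscosity and normal drift.} The slow part of $\rho^8\D w$ is
\[
\rho^4\D A\,e_1+\rho^{17}\D v_2\,e_2,
\]
and its fast part is $O(\rho^{18}K^2)$.

\emph{Nonlinearity.} By (\ref{sizes}),
\begin{gather*}
w_1\pa_1w=O(\rho^6K),\qquad w_2\pa_2w=O(\rho^5K),\\
z\pa_\theta w=O(\rho^5K^2),\qquad\Gamma(w,w)=O(\rho^6).
\end{gather*}
So $Q=O(\rho^5K^2)$. We need a better bound for $[Q_2]$. The terms $w_2\pa_2w_2$ and $z\pa_\theta w_2$ are $O(\rho^{18}K^2)$. Since $A\pa_1Z_2$ is fast,
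\[
[w_1\pa_1w_2]=\rho^{20}[Z_1\pa_1Z_2]=O(\rho^{20}K).
\]
Since $\Gamma^{(1)}([w],[w])$ is fast,
\[
[\Gamma(w,w)]=O(\eta\rho^{-4}\rho^{10}+\eta^2\rho^{-8})=O(\rho^{20}).
\]
Thus $[Q_2]=O(\rho^{18}K^2)$.

We add the fast parts and use $\pa_1Z+2A\pa_1^2\xi'=\pa_1Y$ and $\rho K\le1$. This gives (\ref{Eexp}). Adding the slow parts, we get
\begin{align*}
\rho^{-3}[\R_1]&=\pa_2A+v_2\,\pa_2s+\rho\D A+O(\rho^2K^2),\\
\rho^{-16}[\R_2]&=\pa_2v_2+\rho\D v_2+\rho qA+O(\rho\|Y\|+\rho^2K^2).
\end{align*}
Now $A+sv_2=v_1$, and $\M v=-qA\,(s,1)$ by (\ref{M}). So (\ref{Fexp}) follows, and the proposition is proved.

\section{Vanishing Viscosity with Converging Forces}
Let $\epsilon_0>0$. We choose real eigenvectors $r_\pm$ of $\overline\M$ with eigenvalues $\pm b_0$, and we normalize $r_+=(r_1,r_2)$ by
\begin{equation}\label{normal}
\frac{b_0}{2}\Big(r_1^2+\frac{r_2^2}{2}\Big)=\epsilon_0 .
\end{equation}

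\begin{prop}\label{solve}
For all small $\nu$ there exist $b,\omega,v,Y$ such that $PE=0$, $PF=0$ and
\[
|b-b_0|+|\omega|+\|v-r_+\cos\theta\|+\|Y\|\le2K^{-\frac14}.
\]
\end{prop}
We write $v=r_+\cos\theta+\phi(\theta)+\widetilde v$, where $\langle\widetilde v\rangle=0$. The amplitude and the phase of the layers are fixed by the requirement that the first Fourier coefficient $\widehat\phi(1)$ be a complex multiple of $r_-$. Consider the set of real $(b,\omega,\phi,\widetilde v,Y)$ with
\[
\|Y\|+\|\widetilde v\|\le K^{-\frac12},\qquad |b-b_0|+|\omega|+\|\phi\|\le K^{-\frac14}.
\]
It is a compact convex subset of a finite dimensional space, and (\ref{bounded}) holds on it with $C_0$ independent of $\nu$. We define a continuous map of this set into itself whose fixed points solve the equations.

The new values of $Y$ and $\widetilde v$ are
\[
Y-\pa_1^{-1}PE\qquad\text{and}\qquad\widetilde v-\pa_2^{-1}\big(PF-\langle PF\rangle\big).
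\]
By Proposition \ref{background}(a), $\pa_1^{-1}P$ has norm at most $CK$ on fast functions. On slow functions with $y$-average zero, $\pa_2^{-1}$ has norm at most $1$. By Proposition \ref{expansion}, both new values are $O(\rho K^2)=O(K^{-1})$.

The remaining equation $\langle PF\rangle=0$ can be written as
\begin{equation}\label{mean}
(\D-\overline\M)(r_+\cos\theta+\phi)=G,
\end{equation}
where $G$ is defined to be the left side minus $\rho^{-1}\langle PF\rangle$. By (\ref{Fexp}),
\[
G=O\big(\|\widetilde v\|+\|Y\|+\rho K^2\big)=O(K^{-\frac12}).
\]
On the mode $e^{im\theta}$ the operator in (\ref{mean}) is the matrix $bm^2+i\omega m-\overline\M$. For $m\ge2$ and $b\ge b_0/2$ its eigenvalues have real part at least $b_0$, so its inverse is uniformly bounded. We write $\widehat G(1)=G_+r_++G_-r_-$, and we define the new values by
\begin{gather*}
b+i\omega\mapsto b_0+2G_+,\qquad \widehat\phi(1)\mapsto\frac{G_-\,r_-}{b+i\omega+b_0},\\
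\widehat\phi(m)\mapsto(bm^2+i\omega m-\overline\M)^{-1}\widehat G(m),\qquad 2\le m\le K .
\end{gather*}
The negative modes are given by complex conjugation. The new values of $b-b_0$, $\omega$ and $\phi$ are $O(K^{-\frac12})$, and (\ref{mean}) holds at a fixed point. For large $K$ the set is mapped into itself, and Brouwer's theorem completes the proof.

\begin{thm}\label{every}
Let $f\in\F$ and $\epsilon_0>0$. For all small $\nu$ there exist smooth divergence-free fields $u^{(\nu)}$ such that
\[
\|u^{(\nu)}\|_{L^\infty}\le2\Big(\log\frac1\nu\Big)^{24}
\]
and, as $\nu\to0$,
\[
N_\nu(u^{(\nu)})\to f\quad\text{in }C^\infty(\Tt^3),\qquad \nu\|\na u^{(\nu)}\|_{L^2}^2\to\epsilon_0 .
\]
\end{thm}
It is enough to prove this for a dense set of forces, because the general case then follows by a diagonal choice. By Proposition \ref{background} we may assume that $f=\pa_1^2\xi$. We take the solution given by Proposition \ref{solve}, and we define $u$ and $\pi$ on $\Tt^3$ by
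\[
u(X(y))=J(y)V(y,\zeta\cdot y),\qquad \pi(X(y))=p(y,\zeta\cdot y).
\]
The field $u$ is smooth and divergence-free. By (\ref{push}),
\begin{equation}\label{exact}
(u\cdot\na u-\widetilde\nu\Delta u+\na\pi)\circ X=\big(\A+J^{-T}Dp\big)\big|_{\theta=\zeta\cdot y}.
\end{equation}

We first bound the oscillating part of the right side. The functions $E$, $F$ and $(1-P)(\pa_3X\cdot\A)^\circ$ have norms at most $K^C$, and all their frequencies satisfy $|k|+|m|>K$. For any such function $\psi$ and any fixed $r$,
\[
\|\psi(y,\zeta\cdot y)\|_{C^r(\Tt^3)}\le C_r\lambda^r\sum_{k,m}(|k|+|m|)^r|\widehat\psi(k,m)|\le C_r\nu^{-\frac r2}K^{r+C}e^{-K}.
\]
This tends to zero, because $e^{-K}\le\nu^{L^{1/7}}$. By (\ref{EF}),
\[
\R=\rho^3E+\big(\rho^3(F_1-sF_2),\;\rho^{16}F_2\big).
\]
The factors $s$, $h$ and $J^{-T}$ are bounded in $C^\infty(\Tt^3)$. Therefore the restriction of (\ref{residual}) to $\theta=\zeta\cdot y$ tends to zero in $C^\infty(\Tt^3)$.

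Next we take the average in $\theta$. The pressure does not contribute, and neither do the terms of (\ref{Aexp}) which are linear in $w$. By (\ref{sizes}), the terms quadratic in $w$ are $O(\rho^5K^2)$. Moreover,
\[
V_0\cdot\na V_0=\rho\,\pa_2s\,e_1,\qquad \sum_{i,j=1}^2V_{0,i}V_{0,j}\,\pa_i\pa_jX=\pa_1^2\xi+O(\rho),
\]
where we used $\eta\rho^{-14}=1$. So the average of $\A+J^{-T}Dp$ in $\theta$ is $f+O(\rho)$. Since $X$ tends to the identity in $C^\infty$, it follows from (\ref{exact}) that $u\cdot\na u-\widetilde\nu\Delta u+\na\pi\to f$ in $C^\infty$. Applying $\mathbb P$, we obtain $N_{\widetilde\nu}(u)\to f$ in $\F$.

For the dissipation, we note that $(\na u)\circ X=D(JV)\,J^{-1}$ on $\theta=\zeta\cdot y$, and that
\[
D(JV)=\lambda\,J\pa_\theta w\otimes e_3+O(K^C).
\]
We have $\widetilde\nu^{\frac12}=b^{\frac12}\rho^4\lambda^{-1}$. By (\ref{ansatz}) and Proposition \ref{solve}, $b\to b_0$ and
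\[
\rho^4\pa_\theta w\to-(r_1-sr_2)\sin\theta\;e_1
\]
uniformly. Because $X$ preserves volume and $J\to I$, we conclude from (\ref{normal}) that
\[
\widetilde\nu\|\na u\|_{L^2}^2=b_0\big\langle(r_1-sr_2)^2\sin^2(\zeta\cdot y)\big\rangle+o(1)=\epsilon_0+o(1).
\]
Also, $\|u\|_{L^\infty}=\rho^{-7}(1+o(1))=L^{24}(1+o(1))$.

It remains to replace $\widetilde\nu$ by $\nu$. By (\ref{param}) and (\ref{zeta}), the ratio
\[
t=\frac{\nu}{\widetilde\nu}=\frac{b_0\lambda^2}{b\Lambda^2}
\]
tends to $1$. Since $N_\nu(tu)=t^2N_{\widetilde\nu}(u)$, the fields $u^{(\nu)}=tu$ have all the required properties. This proves the theorem.

\section{Conclusion}
\begin{thm}\label{generic}
Let $\nu_j\to0$ be any sequence in $(0,1)$. There is a dense $G_\delta$ set $\mathcal G\subset\F$ with the following property. For every $f\in\mathcal G$ and every $\epsilon_0>0$ there exist a subsequence of the viscosities, denoted by $\nu$, and smooth stationary solutions $u^{(\nu)}$ of (\ref{nse}) with the force $f$, such that
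\[
\lim_{\nu\to0}\nu\|\na u^{(\nu)}\|_{L^2}^2=\epsilon_0,\qquad \|u^{(\nu)}\|_{L^\infty}\le L^{25},
\]
where $L=\log\frac1\nu$. These solutions satisfy the four-fifths law
\[
\lim_{\nu\to0}\ \sup\Big\{\Big|\frac{S_\parallel(\ell)}{\ell}+\frac45\epsilon_0\Big|\;:\;\nu^{\frac12}L^{26}\le\ell\le L^{-13}\Big\}=0 .
\]
Their Reynolds numbers $Re=U/\nu$ tend to infinity, and
\[
c\,(\log Re)^{-75}\le\frac{\epsilon}{U^3}\le C
\]
for small $\nu$, with positive constants $c,C$ independent of $\nu$.
\end{thm}
For a rational $\alpha>0$ and positive integers $j,n$, let $\mathcal V_{\alpha,n,j}$ be the set of smooth divergence-free fields $u$ such that
\[
\big|\nu_j\|\na u\|_{L^2}^2-\alpha\big|<\frac1n,\qquad \|u\|_{L^\infty}<\Big(\log\frac1{\nu_j}\Big)^{25}.
\]
This set is open for the $C^1$ norm. Let $\mathcal O_{\alpha,n}$ be the union, over $j\ge n$, of the interiors of the sets $N_{\nu_j}(\mathcal V_{\alpha,n,j})$ in $\F$. By Theorem \ref{every}, the union of the sets $N_{\nu_j}(\mathcal V_{\alpha,n,j})$ over $j\ge n$ is dense in $\F$. By Lemma \ref{open}, the open set $\mathcal O_{\alpha,n}$ is dense as well. The space $\F$ is complete, so Baire's theorem shows that
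\[
\mathcal G=\bigcap_{\alpha,n}\mathcal O_{\alpha,n}
\]
is a dense $G_\delta$ set.

Let $f\in\mathcal G$, and let $\alpha_n\to\epsilon_0$ be positive rationals. For each $n$ there are $j\ge n$ and $u\in\mathcal V_{\alpha_n,n,j}$ with $N_{\nu_j}(u)=f$. Passing to a subsequence on which $j$ increases, we obtain the solutions. In the stated range of $\ell$, the right side of the inequality in Lemma \ref{fourfifths} is at most $C(L^{-1}\|\Delta f\|_{L^2}+L^{-2})$. This gives the four-fifths law. By (\ref{balance}) we have $f\ne0$, and $U$ is bounded below. Since also $U\le L^{25}$, it follows that $L^{-1}\log Re\to1$, and this gives the lower bound for $\epsilon/U^3$. The upper bound is (\ref{df}). The proof is complete.

\medskip
For a generic smooth force, then, the dissipation rate of stationary solutions has no preferred inviscid limit: every positive value is attained by flows whose speed is at most a power of $\log\frac1\nu$. In particular, no estimate $\epsilon/U^3\le C\,Re^{-\delta}$ with $\delta>0$ can hold for all solutions of (\ref{nse}) with such a force. The set $\mathcal G$ is not explicit, and the theorem does not decide the question for any particular force, such as an eigenfunction of the Stokes operator. In the construction, the power is supplied through a Fourier mode of small amplitude, which may change along the sequence of viscosities.

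We have not tried to optimize the exponent $25$. To remove the logarithm by this method, one would have to solve the equations of section 4 at fixed $\rho$ and without the cutoff $K$. The obstacle is the term $z\pa_\theta w$, which loses a derivative just as it does in Prandtl's equations \cite{GD}. The mean flow is needed in order to invert $\pa_1$ on the force. It can be removed by a Galilean transformation, but the force then becomes a traveling wave. Whether a generic force admits anomalous dissipation with bounded velocities of mean zero, and whether this can happen from a fixed initial datum as in the formulation of \cite{CTV}, are questions that we leave open.

\begin{thebibliography}{99}
\bibitem{AD} A. Alexakis and C. R. Doering, Energy and enstrophy dissipation in steady state 2d turbulence, Phys. Lett. A 359 (2006), 652--657.
\bibitem{BM} P. Baldi and R. Montalto, Quasi-periodic incompressible Euler flows in 3D, arXiv:2003.14313.
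\bibitem{Bayly} B. J. Bayly, Three-dimensional centrifugal-type instabilities in inviscid two-dimensional flows, Phys. Fluids 31 (1988), 56--64.
\bibitem{BCPW} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith and F. Weber, A sufficient condition for the Kolmogorov 4/5 law for stationary martingale solutions to the 3D Navier-Stokes equations, Comm. Math. Phys. 367 (2019), 1045--1075.
\bibitem{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis and M. Sorella, Onsager critical solutions of the forced Navier-Stokes equations, Commun. Pure Appl. Anal. 23 (2024).
\bibitem{BD} E. Bru\`e and C. De Lellis, Anomalous dissipation for the forced 3D Navier-Stokes equations, Comm. Math. Phys. 400 (2023), 1507--1533.
\bibitem{Ches} A. Cheskidov, Dissipation anomaly and anomalous dissipation in incompressible fluid flows, arXiv:2311.04182.
\bibitem{CP} A. Cheskidov and Q. Peng, Anomalous dissipation at Onsager-critical regularity, arXiv:2512.24568.
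\bibitem{Cheverry} C. Cheverry, Cascade of phases in turbulent flows, Bull. Soc. Math. France 134 (2006), 33--82.
\bibitem{CR} P. Constantin and F. Ramos, Inviscid limit for damped and driven incompressible Navier-Stokes equations in $\Rr^2$, Comm. Math. Phys. 275 (2007), 529--551.
\bibitem{CTV} P. Constantin, A. Tarfulea and V. Vicol, Absence of anomalous dissipation of energy in forced two dimensional fluid equations, Arch. Ration. Mech. Anal. 212 (2014), 875--903; arXiv:1305.7089.
\bibitem{CL} A. D. D. Craik and S. Leibovich, A rational model for Langmuir circulations, J. Fluid Mech. 73 (1976), 401--426.
\bibitem{DF} C. R. Doering and C. Foias, Energy dissipation in body-forced turbulence, J. Fluid Mech. 467 (2002), 289--306.
\bibitem{EP} T. Ellingsen and E. Palm, Stability of linear flow, Phys. Fluids 18 (1975), 487--488.
\bibitem{FT} C. Foias and R. Temam, Structure of the set of stationary solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. 30 (1977), 149--164.
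\bibitem{FM} L. Franzoi and R. Montalto, A KAM approach to the inviscid limit for the 2D Navier-Stokes equations, arXiv:2207.11008.
\bibitem{FV} S. Friedlander and M. M. Vishik, Instability criteria for the flow of an inviscid incompressible fluid, Phys. Rev. Lett. 66 (1991), 2204--2206.
\bibitem{Frisch} U. Frisch, Turbulence: The Legacy of A. N. Kolmogorov, Cambridge University Press, 1995.
\bibitem{GD} D. G\'erard-Varet and E. Dormy, On the ill-posedness of the Prandtl equation, J. Amer. Math. Soc. 23 (2010), 591--609.
\bibitem{HL} P. Hall and W. D. Lakin, The fully nonlinear development of G\"ortler vortices in growing boundary layers, Proc. Roy. Soc. London A 415 (1988), 421--444.
\bibitem{HPZZ} M. Hofmanov\'a, U. Pappalettera, R. Zhu and X. Zhu, Kolmogorov 4/5 law for the forced 3D Navier-Stokes equations, arXiv:2304.14470.
\bibitem{JS} C. J. P. Johansson and M. Sorella, Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field, preprint, 2024.
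\bibitem{LR} Z. Lei and X. Ren, Finite-time blowup for Navier-Stokes with smooth forcing, Part II: Residual correction via oscillatory pulses, arXiv:2611.06869.
\bibitem{LH} A. Lifschitz and E. Hameiri, Local stability conditions in fluid dynamics, Phys. Fluids A 3 (1991), 2644--2651.
\bibitem{NT} Q. Nie and S. Tanveer, A note on third-order structure functions in turbulence, Proc. Roy. Soc. London A 455 (1999), 1615--1635.
\bibitem{Novack} M. Novack, Scaling laws and exact results in turbulence, arXiv:2310.01375.
\bibitem{OpenAI} OpenAI, Finite time blowup for Navier-Stokes, preprint, 2026.
\bibitem{Waleffe} F. Waleffe, On a self-sustaining process in shear flows, Phys. Fluids 9 (1997), 883--900.
\end{thebibliography}
\end{document}
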